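# A universal limit for the Lévy-driven stochastic heat equation in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the weak-noise limit of the multiplicative stochastic heat equation driven by a Lévy basis with positive jumps in dimension $d\ge3$. Under a moment condition, the rescaled fundamental solutions converge to a nondegenerate, function-valued flow whose law depends only on $d$. The condition covers Poisson and gamma noise, truncations of stable noises for which the equation has no solution, and triangular arrays without any regular variation. The main tool is a renormalization of the Lévy measure which has a single expanding direction.

## 1. Introduction

The integrability criteria of Chong and Klüppelberg [7] explain why jump noise and Gaussian noise behave so differently in the stochastic heat equation. The heat kernel on $\mathbb R^d$ is locally $p$-integrable in space and time exactly for $p<\alpha:=1+2/d$. With jump noise, function-valued solutions can therefore exist in every dimension. For the equation
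$$\partial_tu=\tfrac12\Delta u+u\,\dot\Lambda,\tag{1.1}$$
with a centred Lévy basis $\Lambda$, they are constructed in [14, 4, 2].

What these solutions have in common on large scales is much less clear. For $d=1$, weak disorder leads to the equation with Gaussian white noise [1], and for $d=2$ to the critical stochastic heat flow [5, 16]. For $d\ge3$ there is no Gaussian equation. The known continuum limits are driven by stable noise of index below $\alpha$ and attract only correspondingly heavy tails [3, 9]. For indices in $[\alpha,2)$, the truncated solutions tend to zero as the truncation is removed [4]. Yet every Lévy basis with positive jumps, however weak, eventually makes the solution intermittent [2].

This paper identifies the missing limit. In the simplest case, $\Lambda$ is $\beta$ times a fixed basis whose Lévy measure has a finite $\alpha$th moment $\mu_\alpha$. As $\beta\to0$, the solution then has a random limit on a time scale
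$$T(\beta)=\exp\Big(\frac{\pi^2\alpha^{d/2}+o(1)}{\mu_\alpha\beta^\alpha}\Big).\tag{1.2}$$
The limit does not depend on the Lévy measure. It is also the renormalized solution of (1.1) for the stable noises just mentioned.

Section 2 fixes the notation, and Section 3 states the theorem with examples. Section 4 studies a deterministic evolution of Lévy measures. Sections 5 and 6 show that this evolution describes (1.1), and Section 7 completes the proof.

## 2. Preliminaries

Throughout, $d\ge3$, $\gamma=d/2$, and $p_t$ is the heat kernel. We write $q(w)=\alpha-w/\gamma$, so that $\int p_t^{q(w)}\le Ct^{w-1}$. We also put $c_\alpha=t\int p_t^\alpha=(2\pi\alpha^\gamma)^{-1}$.

Let $\Lambda$ be a centred pure-jump basis with Lévy measure $\nu$ on $(0,\infty)$, where $\int z^q\nu(dz)<\infty$ for some $q\in(1,\alpha)$. The fundamental solution of (1.1) is given by its chaos expansion and lies in $L^q$ [14, 2]. Dividing it by $p_{t-s}(y-x)$ gives a random variable $Z(s,x;t,y)$, which we call a *bridge* of duration $t-s$. We write $Z^J$ if the noise is switched off outside the time set $J\subset[s,t]$. For finite $\nu$,
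$$Z^J=e^{-|J|\int z\nu(dz)}\sum z_1\cdots z_m\,\mathfrak b(t_1,x_1;\dots;t_m,x_m).$$
The sum runs over time-ordered sets of atoms $(t_i,x_i,z_i)$ with $t_i\in J$, and $\mathfrak b$ is the finite-dimensional density of the Brownian bridge. Restricting the Brownian bridge to an event $A$ defines $Z^J(A)$. We use the following facts without comment.

1. Bridges have mean one and increase when atoms are added. Switching off noise is a conditional expectation.
2. By shear invariance of the noise, the law of a bridge does not depend on $x,y$.
3. Cutting at fixed times represents a bridge as a mixture of products of independent bridges. Its norms can then be bounded by Minkowski's inequality.

Let $G_\infty$ be the image of $c_\alpha z^\alpha\nu(dz)$ under $u=\gamma^{-1}\log z$. Diffusive rescaling of time by $T$ translates $G_\infty$ by $-\log T$. Put $F(u)=G_\infty((-\infty,u])$ and
$$\mathcal H_s\psi(v)=\int_{-\infty}^0F(s+v+v')\psi(v')\,dv'.$$
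The norm of $\mathcal H_s$ on $L^2(-\infty,0)$ increases continuously from $0$ to $\infty$. We define $s_*=s_*(\nu)$ by $\|\mathcal H_{s_*}\|=1$.

Next, let $X$ be a finite convex combination of bridges $Z^I(0,x_i;T,y_i)$, where $I\subset(0,T)$ is a compact interval. Fix $t\in I$ and put $\tau=t(T-t)/T$. Let $X_r$ be obtained by switching off the noise in $(t-r,t+r)$. Let $W_r(x)$ be the density of the contribution to $X_r$ from paths through $(t,x)$. Thus
$$X_r=\int W_r(x)\,dx,\qquad W_r\le Cr^{-\gamma}X_r,$$
and an additional atom $(t,x,z)$ adds $zW_r(x)$ to $X_r$.

For $f$ on $(0,\infty)$ and $q=q(w)$, set $|f|_q=\max_{j\le4}\sup_y y^{j-q}|f^{(j)}(y)|$. With $h(X,Y)=Y^2f''(X+Y)$, the *response functions* are
$$\chi_r(y)=E\int h(X_r,yW_r(x))\,dx,\qquad \Phi_r(z)=\int_0^z(z-y)y^{-2}\chi_r(y)\,dy.$$
We call them *one-sided* if all noise after time $t$ is switched off as well, and *two-sided* otherwise. Itô's formula and the Poisson perturbation formula [12, Chapter 19] give
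$$Ef(X)-f(1)=\int_I\int\Phi_0\,d\nu\,dt\qquad\text{(one-sided)},\tag{2.1}$$
$$\partial_{\dot\nu}Ef(X)=\int_I\int\Phi_0\,d\dot\nu\,dt\qquad\text{(two-sided)},\tag{2.2}$$
where $\partial_{\dot\nu}$ is the derivative in the direction $\dot\nu$.

A bar indicates the choice $f''(y)=y^{q-2}$. Minkowski's inequality and the bound on $W_r$ yield
$$\bar\chi_r(y)\le C\tau^{w-1}y^q,\qquad \bar\chi_r(y)\le C(y/r^\gamma)^2\bar\chi_r(r^\gamma)\quad(y\le r^\gamma).\tag{2.3}$$
The first constant depends on the $q$th moments of bridges of duration at most $T$.

## 3. The universal limit

**Theorem 3.1.** *For every $d\ge3$ there is a random field $\mathbf Z=(\mathbf Z(s,x;t,y))_{s<t}$ with the following property. Let $\nu_j$ be Lévy measures on $(0,\infty)$. Suppose that, for some $N_j\to\infty$ and every $\lambda>0$,*
$$0<\liminf_j N_j\int z^{\alpha-\lambda/N_j}\nu_j(dz)\le\limsup_j N_j\int z^{\alpha-\lambda/N_j}\nu_j(dz)<\infty.\tag{3.1}$$
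*Then there are $T_j$ with $\log T_j=s_*(\nu_j)+o(N_j)$ such that, in finite-dimensional distributions,*
$$Z_j\big(T_js,\sqrt{T_j}\,x;\,T_jt,\sqrt{T_j}\,y\big)\longrightarrow\mathbf Z(s,x;t,y).$$
*Moreover:*

1. *Each $\mathbf Z(s,x;t,y)$ is strictly positive and nonconstant, with mean one and finite moments of every order in $(0,\alpha)$. It tends to $1$ in $L^1$ as $t-s\to0$.*
2. *The field is $L^1$-continuous, stationary, and independent over disjoint time intervals. The kernels $p_{t-s}(y-x)\mathbf Z(s,x;t,y)$ satisfy the Chapman–Kolmogorov equation.*

**Example 3.2.** Let $\nu\ne0$ satisfy $\int(z^q+z^\alpha)\nu(dz)<\infty$ for some $q<\alpha$, as for Poisson, gamma or inverse Gaussian noise. The bases $\beta\Lambda$ satisfy (3.1) with $N=\beta^{-\alpha}$. On the scale $N$, the function $F$ is asymptotically a step of height $c_\alpha\mu_\alpha\beta^\alpha$. The kernel $1_{\{v+v'>-s\}}$ has norm $2s/\pi$, which gives (1.2).

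**Example 3.3.** Let $a\in(\alpha,2)$. Apply the theorem to vanishing multiples of $z^{-1-a}1_{\{z>1\}}dz$ and rescale. We obtain cutoffs $\varepsilon_j\to0$ and intensities
$$\theta_j\sim\gamma\pi^2\alpha^\gamma(a-\alpha)\frac{\varepsilon_j^{a-\alpha}}{\log(1/\varepsilon_j)}$$
for which the solutions with Lévy measures $\theta_jz^{-1-a}1_{\{z>\varepsilon_j\}}dz$ converge to $\mathbf Z$. Hence all these ill-posed stable equations have the same renormalized solution. Condition (3.1) also holds for the borderline measures $\theta z^{-1-\alpha}(\log z)^m1_{\{z>2\}}dz$ with $m>-1$ and $N=\theta^{-1/(m+2)}$.

**Remark 3.4 (Earlier work).** Two atoms at distance $(t,x)$ act like one atom of size $z_1z_2p_t(x)$. This produces a tail of index $\alpha$ from any Lévy measure. Such pairs are used to prove strong disorder in [17, 2].

Iterating the merger leads to the equation $\partial_sg=\partial_vg+g*g$ of Derrida and Retaux [8]. It is a heuristic renormalization for pinning models [8, 13], and its exponential solutions are studied in [8, 10, 6]. It is also Simon's $A$-equation [15]. The linearization in Section 4 follows the Gelfand–Levitan–Marchenko method of inverse spectral theory. Our task is to derive this equation from (1.1) accurately enough to identify a limit law. The second-moment methods of [5, 16] are unavailable, since bridges have infinite variance.

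**Remark 3.5 (Scope).** The proof uses positivity of the jumps. Beyond the stated asymptotics, $T_j$ is fixed implicitly by the value of one moment. The near-critical limit of lattice polymers, discussed in [11], is not treated.

## 4. Effective Lévy measures

We say that $\nu$ has *size $N$* if it has a smooth density with compact support in $(0,\infty)$ and
$$\int e^{-\lambda u/N}G_\infty(du)\le K(\lambda)/N,\qquad1\le\lambda\le20k.$$
Here $K$ is a fixed locally bounded function, and $k$ is a large number depending only on $K(1)$. Constants may depend on $d$ and $K$. The time $e^{-\sigma}$ is said to have *scale* $\sigma$, and we put $n=n(\sigma)=\sigma\wedge N$. Hats denote Laplace transforms, and
$$g^*_\sigma(dv)=2\sigma^{-2}e^{2v/\sigma}\,dv,\qquad v>0.$$

**Lemma 4.1.** *Let $\nu$ have size $N$. For $n\ge2|s_*|$ there are measures $g_\sigma$ on $(0,\infty)$ whose translates $G_\sigma$ by $-\sigma$ satisfy*
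$$G_\sigma=G_{\sigma'}+\int_\sigma^{\sigma'}G_\rho*g_\rho\,d\rho\quad\text{on }(-\sigma,\infty),\qquad\sigma<\sigma'\le\infty.\tag{4.1}$$
*Furthermore,*
$$\hat g_\sigma(w)\le Ce^{-w\sigma}/n\qquad(k/n\le w\le8k/n),\tag{4.2}$$
$$\int e^{-kv/\sigma}|g_\sigma-g^*_{\sigma+s_*}|(dv)\le C/N\qquad(\sigma\le N).\tag{4.3}$$

*Proof.* By scaling and translation, take $N=1$ and $s_*=0$. For $s=-\sigma<0$, let $\Gamma$ solve $\Gamma=F(s+\cdot)+\mathcal H_s\Gamma$ on $\mathbb R$, and put $P=\partial_s\Gamma$. The Neumann series shows that both are nonnegative. Differentiation gives
$$P=\partial_v\Gamma+\mathcal H_sP,\qquad\partial_v\Gamma=F'(s+\cdot)+\int_{-\infty}^0F'(s+\cdot+v')\Gamma(v')\,dv'.$$
Differentiate the first identity in $s$ and integrate by parts. This yields $(1-\mathcal H_s)(\partial_s-\partial_v)P=P(0)F(s+\cdot)$, whence $(\partial_s-\partial_v)P=P(0)\Gamma$.

Define $g=P*\sum_{j\ge0}\Gamma^{*j}$, with convolutions on $(0,\infty)$. Then $\hat g=\hat P/(1-\hat\Gamma)$ satisfies $\partial_s\hat g=w\hat g-g(0)+\hat g^2$. This is the differential form of (4.1).

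Since $F$ is increasing,
$$\Gamma\le\Big(1+\int_{-\infty}^0\Gamma\Big)F(s+\cdot),\qquad0\le P-F'(s+\cdot)\le\Big(\Gamma(0)+\int_{-\infty}^0P\Big)F(s+\cdot).$$
As long as $\|\mathcal H_s\|\le1-c$, the two integrals and $\Gamma(0)$ are $O(e^s)$. This proves (4.2) in that range, and (4.1) for $\sigma'=\infty$.

It remains to consider $s$ near $0$. By Helly's theorem, the increasing functions $0\le F\le Ce^u$ with $\|\mathcal H_0\|=1$ give a compact set of Hilbert–Schmidt operators. Each kernel is nonnegative and irreducible on its support. The top eigenvalue $\lambda_s$ is therefore simple, with a uniform gap.

The normalized eigenfunction extends to $\mathbb R$ by $\psi=\lambda_s^{-1}\mathcal H_s\psi$. It satisfies $0\le\psi,\psi'\le Ce^v$ and $\psi(0)\ge c$. Both $\mathcal H_s$ and $\psi(0)$ are Lipschitz in $s$, and
$$\partial_s\lambda_s=\lambda_s\langle\psi,\psi'\rangle=\tfrac12\lambda_s\psi(0)^2.$$
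Thus $1-\lambda_s=\frac12\sigma\psi(0)^2(1+O(\sigma))$. Separating the top eigenspace in the equations for $\Gamma$ and $P$, we find
$$\Gamma=\frac2\sigma\frac{\psi}{\psi(0)}+O(e^v),\qquad P=\frac2{\sigma^2}\frac{\psi}{\psi(0)}+F'(s+\cdot)+O(e^v/\sigma).$$
In the convolution algebra $L^1(e^{-kv/\sigma}dv)$, these functions equal $2/\sigma$ and $2/\sigma^2$ up to a relative error $O(\sigma)$. For large $k$, the norm of $\Gamma$ is at most $1/2$. Summing the series gives (4.2) and (4.3). ∎

By (4.1) and (4.2), the measures $G_\rho$ with $\sigma\le\rho\le\sigma+n$ are dominated by a single measure, against which $e^{-ku/n}$ has integral at most $C/n$. Integrating first in $\rho$ on each such block gives
$$\int_\sigma^\infty\hat g_\rho(w)\,d\rho\le\frac C{nw},\qquad w\ge k/n.\tag{4.4}$$
The same bound holds for $g^*$.

## 5. Factorization of response functions

From now on, $\nu$ has size $N$ and all scales exceed a large constant $\sigma_0$. Response functions are needed only at scales up to $3N\log^2N$ and at $r=0$. Put $L=\log^2n$ and $q_\sigma=q(k/n)$. A quantity is *negligible* if it is $O(n^{-m})$ for every $m$.

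A *window* of scale $\sigma$ and depth $\ell\ge1$ is a bridge $Z^I(0,0;T,0)$ with $T=e^{-\sigma}$ and an interval $I\subset[Te^{-\ell},T-Te^{-\ell}]$. We say that $(B_c)$ holds at $\sigma$ if, at this scale and all finer ones, bridges $Z$ and windows $X$ of depth $\ell\le n$ satisfy
$$\|Z\|_{q_\sigma}\le C_0,\qquad E|Z-1|\le n^{-c},\qquad EX^{q_\sigma}-1\le C_0(\ell+L)/n.$$

**Lemma 5.1.** *Let $q(1/2)\le p\le q_\sigma$, and suppose that bridges of duration at most $e^{-\sigma}$ are bounded in $L^p$. Let $Z$ be such a bridge, and let $Z'$ arise by switching off the noise in an interval $J$. Let $\Delta$ be the distance of $J$ from the two end times.*

1. *If $A$ is the event that the centred path oscillates by more than $\lambda|J|^{1/2}$ on $J$, then $\|Z(A)\|_p\le Ce^{-c\lambda^2}$.*
2. *If $|J|\le Ce^{-L}\Delta$, then $\|Z-Z'\|_p$ is negligible.*

*Under $(B_c)$ we also have:*

3. *If $\Delta\ge e^{-\ell}|J|$ with $\ell\le n/2$, then $\|Z-Z'\|_p^2+\|(Z-\frac54Z')_+\|_p^p\le C(\ell+L)/n$.*
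4. *For every mixture $X$ of such bridges, $E[X^{-1};X<1/2]$ is negligible.*

*Proof.* We may assume that the bridge has slope zero.

(1) Cover $A$ by the events that an increment over a dyadic subinterval of generation $i$ exceeds $c\lambda2^{-i/4}|J|^{1/2}$. Each depends on two times only, so its contribution has norm at most $C$ times its probability.

(2) By (1), we may discard paths that oscillate by more than $L|J|^{1/2}$ on $J$. Split the others according to the cube of side $L|J|^{1/2}$ in which they enter $J$. Given the noise outside $J$, the resulting terms of $Z-Z'$ are centred, and they form boundedly many independent families. The von Bahr–Esseen inequality [18] bounds the $p$th moment by
$$C\sum P(\text{cube})^p\le C(L^de^{-\gamma L})^{p-1}.$$

(3) Use (2) to remove thin layers at both ends of $J$, and cut there. The middle factor is a window $X$ of depth at most $\ell+L$. Now use $\|X-1\|_p^2+\|(X-\frac54)_+\|_p^p\le C(EX^p-1)$.

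(4) Revealing the noise in time gives a martingale without negative jumps. After any stopping time, its relative evolution is again that of a mixture of bridges. By Doob's inequality, it falls by a factor $2^{-1/m}$ with conditional probability at most $Cmn^{-c}$. Hence $P(X<2^{-i})\le(Cmn^{-c})^{mi}$ for all $i,m$. ∎

**Lemma 5.2.** *If $\sigma\ge N\log^2N$, then $\|Z-1\|_{q_\sigma}$ is negligible for all bridges of scale $\sigma$. For general $\sigma$, let $c\le1/3$. Suppose that every window of scale $\rho\ge\sigma+1$ and depth $\ell\le2\sqrt n$ satisfies*
$$EX^{q(w)}-1\le C\int_\rho^{\rho+\ell+2}\hat g_{\rho'}(w)\,d\rho'+\frac{L+\ell n^{-c}}n,\qquad k/n\le w\le\tfrac12,\tag{5.1}$$
*where $n=n(\rho)$ and $g$ may be replaced by $g^*$. Then $(B_{c/3})$ holds at $\sigma$. The constant $C_0$ does not depend on $c$, provided $\sigma_0$ is large.*

*Proof.* Let $S<\infty$ be the supremum of $EZ^{q(k/N)}$ over durations up to $T$. By (2.1), $S-1\le CST^{k/N}$. This proves the first claim.

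For the second, we proceed towards coarser scales in unit steps. A bridge of duration $T$ has norm at most $C_0^3$ by the previous step, so Lemma 5.1(2) applies. Cut it at distances $t_i$ from either end, where $t_0=T/3$, $t_{i+1}=t_ie^{-\sqrt{n_i}}$ and $n_i=n(\log(1/t_i))$. Stop at scale $N\log^2N$, and remove a thin layer around each cut. Up to a negligible error, the norm of the bridge is at most the product of the norms of the resulting windows.

By (4.4) and (5.1), the logarithm of this product is at most $C/(nw)+Cn^{-c}\log^2n$. Taking $w=k/n$ and $w=1/2$ gives the first two bounds in $(B_{c/3})$. For a window of depth $\ell$, only scales within $C(\ell+L)$ of $\sigma$ contribute, and (4.2) gives the third. ∎

Consider the response at time $t$, and let $r\le\delta$. Let $U(x)$ be the total mass of the backward solution from $(t,x)$, with noise only at time distances in $[r,\delta]$. Let $V(x)$ be its forward analogue. Put $Q=UV$ in the two-sided case and $Q=U$ in the one-sided case. With $B_x$ the ball of radius $L\sqrt\delta$ around $x$, set
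$$\zeta(x)=\int_{B_x}(Q(x')-1)\,dx'.$$
The law of $(Q,\zeta)$ depends neither on $x$ nor on $X,f$. The essential point below is that the error is smaller than $1/n$.

**Proposition 5.3.** *Let $\delta=e^{-\sigma}$ and $R=\delta e^{2L}\le\operatorname{dist}(t,\partial I)$. Assume $(B_c)$ at $\sigma-3L$. Let $|f|_q\le1$ and $q(1/2)\le q\le p\le q_{\sigma-3L}$. Suppose that $\bar\chi_R(y)\le My^p$ for all $y$, where $M\ge C_Xe^{-n}$. There are $\epsilon,c'>0$, depending only on $d$ and $c$, such that the following hold.*

(a) *$\bar\chi_r(y)\le CMy^p$ for all $r\le R$.*

(b) *If $r\le\delta$ and $y\ge(\delta e^L)^\gamma$, then*
$$\chi_r(y)=E\chi_\delta(yQ)+O(n^{-1-c'}My^p).$$

(c) *If $\delta e^{-2L}\le r\le\delta$ and $y=n^{-\epsilon}\delta^\gamma$, then*
$$\chi_r(y)=E\Big[\Big(\frac{yQ}{\zeta_++yQ}\Big)^2\chi_\delta(\zeta_++yQ);\,Q>2\Big]+O(n^{-1-c'}My^p).$$

(d) *If $r=\delta e^{-\ell}$, $L\le\ell\le n/2$ and $y\le(\delta e^{-L})^\gamma$, then*
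$$\bar\chi_r(y)\le C(\ell/n)\,My^p\,(1\wedge yr^{-\gamma})^{2-p}.$$

Here $C_X$ depends only on the moment bound in (2.3) and on $\max_i|x_i-y_i|/\sqrt T$. In applications, $M$ will be at least an initial bound from (2.3), so the condition $M\ge C_Xe^{-n}$ is harmless.

*Proof.* Take $t=0$, $\delta'=\delta e^L$ and $\omega=(L/n)^{1/2}$. The function $\bar h$ is decreasing in $X$ and convex in $Y$. As functions of $Y$, $\bar h/Y$ increases and $\bar h/Y^2$ decreases. Moreover,
$$|\partial_Y^2h|\le C\bar h/Y^2,\qquad|\partial_Xh|+Y|\partial_X\partial_Yh|\le C\bar h/(X+Y).\tag{5.2}$$
We abbreviate $\bar h(Y)=\bar h(X_R,Y)$ and measure errors in units of $My^p$.

*Step 1: a norm.* For a random field $Y(x)$, let $[Y]$ be the least number such that
$$E\int\bar h(y|Y(x)|)\,dx\le M(y[Y])^p\quad\text{for all }y>0.$$
By convexity this is a norm, and $[W_R]\le1$. If $Q$ is stationary and independent of $(Y,X_R)$, then $[QY]\le\|Q\|_p[Y]$. For $Y,Y'\ge0$, the inequality $Y'\bar h(Y)/Y\le\eta\bar h(Y+Y'/\eta)$ with $\eta=[Y']/[Y]$ gives
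$$E\int\bar h(yY)\,\frac{Y'}Y\,dx\le C[Y]^{p-1}[Y']\,My^p.\tag{5.3}$$

*Step 2: reduction to single bridges.* Condition on the noise outside $(-R,R)$. Then $X_r$ is an integral of bridges with endpoints $\mathbf x=(x_-,x_+)$ against a measure $m$ of mass $X_R$. Also $W_R(x)=\int\mathfrak b_{\mathbf x}(x)\,m(d\mathbf x)$, where $\mathfrak b_{\mathbf x}$ is the midpoint density. Call $\mathbf x$ *regular* for $x$ if $|x_\pm-x|\le n\sqrt R$.

Suppose that $|Y(x)|\le\int Y_{\mathbf x}(x)\,m(d\mathbf x)$, where $Y_{\mathbf x}$ depends only on the noise in $(-R,R)$. Assume:

- For regular $\mathbf x$, we have $Y_{\mathbf x}(x)\le\mathfrak b_{\mathbf x}(x)(S+S')$. Here the law of $S$ does not depend on $(x,\mathbf x)$, and $\|S'\|_p$ is uniformly negligible.
- For all $\mathbf x$, we have $\|Y_{\mathbf x}(x)\|_p\le e^{C\sigma}k_{\mathbf x}(x)$, where $k_{\mathbf x}(x)=\exp(-c\operatorname{dist}(x,[x_-,x_+])^2/R)$.

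We claim that $[Y]\le\|S\|_p$ up to a negligible term.

For the part involving $S$, apply Jensen's inequality to the mixture and integrate first over the outer noise.

For $S'$, use $\bar h(X,Y)\le Y^pX^{q-p}$ and the conditional Minkowski inequality. It then suffices that $E\int W_R^pX_R^{q-p}\le C\sigma M$. This holds because each dyadic level of $W_R/X_R\le CR^{-\gamma}$ contributes at most $CM$, while all levels below $e^{-C\sigma}$ together contribute at most $e^{-\sigma}EX_R^q$.

The irregular part is bounded in the same way by
$$e^{C\sigma}E\Big[X_R^{q-1}\iint_{\rm irregular}k_{\mathbf x}(x)\,dx\,m(d\mathbf x)\Big].$$
By the Hölder and Minkowski inequalities and Gaussian tails, this is at most $C_Xe^{-cn^2}$. The claim follows.

For every field below, the second assumption follows from the moment bound and Lemma 5.1(1). To check the first, shear the noise on each side of time $0$ so that $x_\pm=x=0$. This changes $U$ and $V$ by $O(ne^{-L})$ in $L^p$. Also, $\mathfrak b_{\mathbf x}$ is constant on $B_x$ up to a negligible relative error.

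*Step 3: factorization of $W$.* Put $e=W_r-QW_\delta$. Let $\mathcal F$ be generated by all noise except that at times $\delta\le|t|\le\delta'$. We claim that
$$[W_r]\le C,\quad[W_\delta-W_{\delta'}]\le C\omega,\quad[e]\le C\omega^2,\quad[E(e\mid\mathcal F)]\text{ is negligible}.\tag{5.4}$$
The two sides of time $0$ are independent, so it is enough to treat the forward side. The first two bounds follow from $(B_c)$ and Lemma 5.1(3).

For the third, remove a thin layer around time $\delta$ and cut there. Up to a negligible error in total variation, the position at that time has law $\mu(d\xi)=p_\delta(\xi)d\xi$. Let $Z_1(\xi)$ and $Z_2(\xi)$ be the bridges before and after the cut. The factorization error becomes
$$\tfrac12\iint\big(Z_1(\xi)-Z_1(\xi')\big)\big(Z_2(\xi)-Z_2(\xi')\big)\,\mu(d\xi)\mu(d\xi').$$
Switching off the noise in $[\delta e^{-L},\delta']$ changes each $Z_i$ by $O(\omega)$. What remains depends only negligibly on $\xi$, by Gaussian total variation bounds. The two factors are independent, so the norm is $O(\omega^2)$.

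The last claim in (5.4) holds because the positions at times $\delta$ and $\delta'$ are independent up to a negligible error in total variation.

The same estimates apply to starting points in $B_x$. Lemma 5.1(3) also gives
$$[(W_r-2W_\delta)_+]^p\le C\ell/n\quad\text{for }r=\delta e^{-\ell},\ L\le\ell\le n/2,\tag{5.5}$$
and likewise for the pair $(\delta,\delta')$.

*Step 4: lower tails.* For $r_1\le r_2\le R$ we have $\bar h(X_{r_1},Y)\le(1\vee X_{r_2}/X_{r_1})\bar h(X_{r_2},Y)$. Suppose that $Y$ increases with the atoms. Condition on the noise outside $(-r_2,r_2)$. By the Harris inequality [12, Theorem 20.4], increasing and decreasing functions of the remaining atoms are negatively correlated. Lemma 5.1(4) therefore shows that $E\bar h(X_{r_1},Y)\le CE\bar h(X_{r_2},Y)$, and that $\{X_{r_1}<X_{r_2}/2\}$ contributes negligibly.

This proves (a). For $y\ge r^\gamma$, part (d) follows from $W_r\le2W_\delta+(W_r-2W_\delta)_+$ and (5.5), since $\bar\chi_\delta(y)$ is negligible by (a) and (2.3). For smaller $y$, use (2.3) again. In the remaining error bounds we may assume
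$$X_r\ge X_\delta/2\ge X_{\delta'}/4\ge X_R/8.$$

*Step 5: the first argument of $h$.* We replace $X_r$ by $\tilde X$. In (b), take $\tilde X=X_\delta$. In (c), work on $\{Q>2\}$ and take $\tilde X=X_\delta+\zeta_+W_\delta$. By (5.2), the error is at most
$$C\bar h(yW_r)\Big(1\wedge\frac{|X_r-\tilde X|}{X_\delta+yW_r}\Big).\tag{5.6}$$
Split $X_r-X_\delta=\int(W_r-W_\delta)$ into the parts over $B_x$ and its complement.

In (b), the part over $B_x$ has norm $O(|B_x|)$. Its contribution is $O(|B_x|/y)$ by (5.3), which is negligible.

In (c), subtracting $\zeta_+W_\delta(x)$ from this part leaves
$$\int_{B_x}e(x')\,dx'+\int_{B_x}(Q(x')-1)\big(W_\delta(x')-W_\delta(x)\big)dx'-\zeta_-(W_\delta-W_{\delta'})-\zeta_-W_{\delta'}.$$
Here $\|Q-1\|_p\le C\omega$. By Step 3 and independence, the first three terms have norm $O(|B_x|\omega^2)$. The last is a negligible multiple of $X_{\delta'}$, because $\zeta_-\le|B_x|$. Since $[W_r1_{\{Q>2\}}]\le C\omega$, inequality (5.3) bounds the contribution by $CL^dn^\epsilon\omega^{p+1}$. This is $O(n^{-1-c'})$ for small $\epsilon$.

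Let $\Xi$ be the part over the complement of $B_x$. Let $\mathcal C$ be the cylinder with time interval $[-\delta,\delta]$ and the concentric ball of half the radius. Obtain $\Xi'$ from $\Xi$ by averaging over the noise in $\mathcal C$, and $Q'$ from $Q$ by keeping only paths within $\mathcal C$. Lemma 5.1(1) and Step 2 show that $\delta^{-\gamma}[\Xi-\Xi']$ and $\|Q-Q'\|_p$ are negligible. Up to an error $O(\omega^{2p})$, we must therefore bound
$$E\int\bar h(yQ'W_\delta)\,(1\wedge|\Xi'|/X_\delta)\,dx,$$
where $Q'$ is independent of all other variables.

Given the noise outside $(-\delta,\delta)$, the mean of $|\Xi'|$ is at most $Cn^{-c}X_\delta$. By (5.5), the event $\{W_\delta>4W_{\delta'}\}$ thus contributes $O(Ln^{-1-c})$. On its complement, replace $W_\delta$ by $4W_{\delta'}$ and condition on the noise outside $(-\delta',\delta')$. The mean of $|\Xi'|$ is then a negligible multiple of $X_{\delta'}$, by Lemma 5.1(2) and $W_{\delta'}\le C\delta'^{-\gamma}X_{\delta'}$.

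*Step 6: the second argument of $h$.* In (c), replacing $W_r$ by $QW_\delta$ on $\{Q>2\}$ costs $O(\omega^{p+1})$ by (5.3). The resulting expectation is the one asserted. The event $\{Q\le2\}$ contributes at most $C\bar\chi_\delta(y)+C\omega^{2p}My^p$. The proof of (d) for the pair $(\delta,\delta')$ bounds $\bar\chi_\delta(y)$ by $CLn^{-1-\epsilon(2-p)}My^p$. This proves (c).

In (b), Taylor's formula gives
$$h(X_\delta,yW_r)-h(X_\delta,yQW_\delta)=ye\,\partial_Yh(X_\delta,yQW_\delta)+O(\bar h(y|e|)).$$
The remainder contributes $O(\omega^{2p})$. If $\delta$ is replaced by $\delta'$ inside $\partial_Yh$, the coefficient of $e$ is $\mathcal F$-measurable, and the term is negligible by (5.4).

By (5.2) and (5.3), this replacement costs at most $C[e]([Y_1]+[Y_2])^{p-1}$, where
$$Y_1=Q|W_\delta-W_{\delta'}|,\qquad Y_2=(1\wedge|X_\delta/X_{\delta'}-1|)\,QW_{\delta'}.$$
We have $[Y_1]\le C\omega$, and conditioning on $\mathcal F$ gives $[Y_2]^p\le Cn^{-c}$. This proves (b). ∎

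Part (a) does not require the noise to be on throughout $(t-R,t+R)$. Applying it with $R=e^{-N}$, or using (2.3) directly if $w\le20k/N$, gives the crude bound
$$\int\bar\Phi_0\,d\nu\le CN^{-1}e^{wN}\tau^{w-1}\tag{5.7}$$
for all functionals used below and all $t\in I$.

It will be convenient to write $\phi_\rho(u)=y^{-\alpha}\chi_r(y)$, where $r=e^{-\rho}$ and $y=e^{\gamma u}$. For a test function with exponent $q(w)$, set
$$w_\rho=w\wedge\frac{k}{n(\rho/2)},\qquad\|\phi_\rho\|=\sup_ue^{w_\rho(u\vee-\rho)}|\phi_\rho(u)|.$$
Then $|\chi_r(y)|\le\|\phi_\rho\|y^{q(w_\rho)}$, and (2.3) gives
$$\|\bar\phi_\rho\|\le C\tau^{w-1}e^{(w-w_\rho)\rho}.\tag{5.8}$$

## 6. Approximation over a polynomial range of scales

For a measure $g$, put $g[f]=\int e^{-\alpha\gamma v}f(e^{\gamma v})g(dv)$. For a window $X$ and a family $(g_\rho)$, put
$$\operatorname{Err}(g)=\Big|Ef(X)-f(1)-\int_Ig_{\log(1/\tau)}[f]\,\frac{dt}\tau\Big|.$$

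**Proposition 6.1.** *There is $a\in(0,1/10)$ such that the following holds for large $N$ and $n\ge N^{1-2a}\vee4|s_*|$. Condition $(B_{1/18})$ holds at $\sigma$. For every window of scale $\sigma$ and depth $\ell\le n/10$, every $w\in[k/n,4k/n]$ and every $f$ with $|f|_{q(w)}\le1$,*
$$\operatorname{Err}(g)\le\frac Cn\big(1+\ell n^{-1/5}+\ell(\ell/n)^{1/2}\big).\tag{6.1}$$
*If $\sigma\le N/2$, then also*
$$\operatorname{Err}(g^*_{\cdot+s_*})\le\frac{C\ell}\sigma\big(\sigma^{-1/5}+(\ell/\sigma)^{1/2}+\sigma/N\big).\tag{6.2}$$

*Proof.* Let $\mathcal E(\sigma)$ be the supremum of $\sqrt n\operatorname{Err}(g)$ over these $f$ and all windows of depth at most $2\sqrt n$. For $\sigma\ge N\log^2N$, the errors are negligible by Lemma 5.2. We proceed towards coarser scales in unit steps.

At the finer scales, (6.1) implies (5.1) with $c=1/6$. To see this, take $f(y)=(1+y)^q-1-qy$ and note that $EX^q-1\le C(Ef(X)-f(1))$. Hence $(B_{1/18})$ holds at $\sigma$.

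Now use (2.1). By (5.7), times within $e^{-\sigma-\ell-\sqrt n}$ of $\partial I$ contribute negligibly. Fix any other time. Put $\rho_0=\sigma+\ell+2\sqrt n$ and $\rho_{i+1}=\rho_i+\sqrt{n_i}$, where $n_i=n(\rho_i)$, and stop at $2N\log^2N$.

The variable $U$ belonging to step $i$ differs negligibly from a window of scale $\rho_i-L$. We may therefore bound its moments by (5.1). Starting from (5.8), parts (a), (b) and (d) of Proposition 5.3 give
$$\|\bar\phi_{\rho_i}\|\le M_i:=C\tau^{w-1}(n_i/n)^C.$$

Set $\varphi_\rho(u)=c_\alpha^{-1}z^{-\alpha}\Phi_{e^{-\rho}}(z)$ with $z=e^{\gamma u}$, and $J_i=\int\varphi_{\rho_i}\,dG_{\rho_i}$. The last $J_i$ equals $\int\Phi_0\,d\nu$ up to a negligible multiple of $M_i$. To compare $J_{i+1}$ with $J_i$, define
$$f_i(y)=y^\alpha\int_{u>-\rho_i+2L}\varphi_{\rho_i}(u+\gamma^{-1}\log y)\,G_{\rho_{i+1}}(du).$$
It satisfies $|f_i|_{q(w_{\rho_i})}\le CM_i/n_i$. No derivatives are lost here, because $\Phi_r''(z)=z^{-2}\chi_r(z)$.

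By Proposition 5.3(b), the corresponding part of $J_{i+1}$ is $Ef_i(U)+O(M_in_i^{-2})$. By the definition of $\mathcal E$,
$$Ef_i(U)=f_i(1)+\int_{\rho_i}^{\rho_{i+1}}g_\rho[f_i]\,d\rho+O\big(M_in_i^{-3/2}\mathcal E(\rho_i-L)+M_in_i^{-2}\big).$$
By (4.1), the main terms equal $J_i+O(M_in_i^{-2})$, apart from contributions of the strip $-\rho_{i+1}<u\le-\rho_i+2L$.

Each strip contribution is at most $CM_in_i^{-1/2}$ times the weighted mass of the strip, by (4.2) and Proposition 5.3(d). The strips have bounded overlap. Their weighted masses therefore sum to $O(1/n_i)$ over a block of length $n_i$.

At scale $\rho_0$, condition $(B_{1/18})$ shows that $X_r-1$ and $W_r/p_\tau-1$ have $L^q$-norms $O(((\ell+\sqrt n)/n)^{1/2})$. With this relative error, we may replace $\Phi_r(z)$ by
$$\int\tilde f(zp_\tau(x))\,dx,\qquad\tilde f(y)=f(1+y)-f(1)-yf'(1).$$
Then $\varphi(u)$ is the function $e^{-\alpha\gamma v}\tilde f(e^{\gamma v})$, convolved with a fixed probability measure with exponential tails and evaluated at $v=u-\log\tau$. This function differs from $1_{\{v>0\}}e^{-\alpha\gamma v}f(e^{\gamma v})$ by $O(e^{-c|v|})$. After integration against $dt/\tau$, dropping both this difference and the convolution costs $O(e^{-w\sigma}/n)$. Finally, replacing $G_{\rho_0}$ by $G_{\log(1/\tau)}$ has relative cost $O((\ell+\sqrt n)/n)$.

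Altogether,
$$\operatorname{Err}(g)\le\frac{Ce^{-k\sigma/N}}n\Big(1+\ell\Big(\frac{\ell+\sqrt n}n\Big)^{1/2}+\ell\,\Sigma\Big),\qquad\Sigma=\sum_i\Big(\frac{n_i}n\Big)^C\frac{\mathcal E(\rho_i-L)+n_i^{-1/4}}{\sqrt{n_i}}.$$
Take $\ell\le2\sqrt n$ and apply Gronwall's lemma. The factor $e^{-k\sigma/N}$ controls the scales beyond $N$, and we obtain
$$\mathcal E(\sigma)+\Sigma\le C(N/n)^{C'}N^{-1/4}\log^2N.$$
For small $a$ this is at most $n^{-1/5}$. This proves (6.1) and closes the induction.

For (6.2), use (4.3) to replace $g$ by $g^*_{\cdot+s_*}$ before dropping the convolution. The density of $g^*$ varies on the scale $\sigma$, so that step now costs only $O(\ell/\sigma^2)$. ∎

## 7. Contraction and proof of the main theorem

Proposition 6.1 does not reach scales of order one. To get there, we deform the Lévy measure while keeping one moment fixed, and show that all other observables hardly move.

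Let $c_1$ be the exponent $c'$ of Proposition 5.3 for $c=1/18$. Put $\kappa=(a\wedge c_1)/4$ and $b=\kappa/2$. Let $\mathcal A_\sigma$ consist of the functions that are holomorphic in the sector $|\arg y|<1+1/\log\sigma$ and satisfy, for some $w\in[k/n,4k/n]$,
$$|f(y)|\le|y|^{q(w)}\exp(|\arg y|\log^3\sigma).$$
Cauchy's estimates give $|f|_{q(w)}\le C\log^{12}\sigma$.

We call a measure $\nu$ of size $N\ge N_0:=\sigma_0^{1/(1-a)}$ *tuned* if
$$|s_*|\le N^{1-3a/2}\qquad\text{and}\qquad\operatorname{Err}(g^*)\le\ell\sigma^{-1-\kappa/4}.\tag{7.1}$$
The second bound is required for all $\sigma\in[\sigma_0,N^{1-a}]$, all windows of scale $\sigma$ and depth $\ell\le\sigma^{1-\kappa}$, and all $f\in\mathcal A_\sigma$. By Lemma 5.2 and Proposition 6.1, a tuned measure satisfies $(B_c)$ at $\sigma_0$ for some fixed $c>0$.

Let $X^\circ$ be the window of scale $\sigma_0$ with noise in its middle third. Put $\mathcal R(\nu)=E(X^\circ)^{q_{\sigma_0}}$. By (2.2), $\mathcal R(\theta\nu)$ has a strictly positive derivative in $\theta$.

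**Proposition 7.1.** *Let $\sigma_0$ be large and $\nu$ tuned. Let $\dot\nu=\nu'-\nu''+\lambda\nu$, where $\nu',\nu''$ have size $N$ and $\lambda$ is determined by $\partial_{\dot\nu}\mathcal R=0$. For the windows and functions in (7.1),*
$$|\partial_{\dot\nu}Ef(X)|\le\frac{C\ell\log^{12}\sigma}\sigma\Big((\sigma/N)^{7/8}+N^{-b}/\sigma\Big).\tag{7.2}$$
*For each fixed $X$ as in Section 2 and each $q\in[q_{\sigma_0/2},q_{\sigma_0}]$,*
$$|\partial_{\dot\nu}EX^q|\le C(X,\sigma_0)N^{-b}.\tag{7.3}$$

*Proof.* All responses are two-sided. In the setting of (7.3), put $\sigma=\sigma_0$ and let the initial bounds depend on $X$. Set $\sigma_t=\sigma\vee\log(1/\operatorname{dist}(t,\partial I))$.

*Step 1: a recursion.* Let $D$ be a finite linear combination of responses $\phi$, and let $\rho\ge8\sigma_t$ for each of them. Let $\mathsf d$ bound $\|D_{\rho'}\|$ on $[\rho/2,\rho]$. Let $M$ bound the corresponding sum of the norms of the $\bar\phi$, including absolute coefficients and the factors $C\log^{12}\sigma$.

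Put $\vartheta=n^{-1}$ for $\rho\le N^{1-a}$ and $\vartheta=n^{-1-c_1}$ otherwise. In the first range, read $g^*$ for $g$. For $\ell\le n^{1-\kappa}/4$ and $u\ge-\rho+L$, we claim that
$$D_{\rho+\ell}(u)=D_\rho(u)+2\int_\rho^{\rho+\ell}\!\!\int D_\rho(u+v)\,g_{\rho'}(dv)\,d\rho'+O(n^{-9\kappa/8}\mathsf d+\vartheta M)e^{-w_\rho u}.\tag{7.4}$$
For $u\le-\rho+n^{1-\kappa}$, we claim that
$$|D_\rho(u)|\le C(n^{-\kappa}\mathsf d+\vartheta M)e^{w_\rho\rho}.\tag{7.5}$$

Let $\chi$ be the combination corresponding to $D_\rho$, and let $p=q(w_\rho)$. Since $|\arg(X+yW)|\le|\arg y|$, the function $\chi$ is holomorphic in the sector of $\mathcal A_{2\sigma}$. It is bounded there by $M|y|^p\exp(|\arg y|\log^3\sigma)$, where $\sigma$ is the largest scale among the components. We have $\log^3(\rho-L)\ge\log^3\sigma+2\log n$. The three-lines theorem therefore shows that $\chi/(\mathsf d+n^{-2}M)\in\mathcal A_{\rho-L}$.

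Apply Proposition 5.3(b), and then (7.1) or (6.1) successively to $U$ and $V$. The cross term is $O(n^{-2\kappa}\mathsf d)$, and (7.4) follows.

For (7.5), let $r=e^{-\rho}$ and distinguish three cases.

- If $y\le Cn^{-\epsilon}r^\gamma$, use Proposition 5.3(d).
- Otherwise, if $y\le(re^{L+1})^\gamma$, use part (c) with $\delta^\gamma=n^\epsilon y$. Its main term is at most $C\mathsf d\,y^pE[Q^p;Q>2]\le C\mathsf d\,y^pL/n$.
- In the remaining case, use part (b) with $(\delta e^L)^\gamma=y$. On $\{Q\le2\}$ the previous cases apply, while $E[Q^p;Q>2]\le Cn^{-\kappa}$.

*Step 2: the limiting equation.* Consider
$$\partial_\rho\Psi_\rho(u)=2\int\Psi_\rho(u+v)g^*_\rho(dv)\quad(u>-\rho),\qquad\Psi_\rho(-\rho)=0,$$
with data at $\rho=1$. Direct differentiation shows that the solution is $\Psi_\rho=(\partial_u+2/\rho)^2B$. Here
$$B(u)=\int_0^\infty ve^{2v}\Psi_1(u+v)\,dv\quad(u\ge-1),$$
and $B$ is continued to $u\le-1$ as a $C^1$ function of the form $\Pi u^4+\Pi'u$. Matching at $u=-1$ gives
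$$\Pi=\tfrac13\int_0^\infty(1+v)e^{2v}\Psi_1(v-1)\,dv.$$
Consequently, uniformly in $\rho\ge1$ and in our weighted norms,
$$\Psi_\rho=\Pi\,\psi^*_\rho+O(\|\Psi_1\|),\qquad\psi_\rho^*(u)=4u^2(1+u/\rho)(3+u/\rho)1_{[-\rho,0]}(u).$$
Thus one mode grows like $\rho^2$, and the remainder stays bounded.

Fix a large $A$ and put $\rho_j=16\sigma_0A^j$. Let $\Pi_j$ be the functional $\Pi$ applied to $u\mapsto D_{\rho_j}(\rho_ju)$. Let $\mathsf d_j,M_j$ be the bounds of Step 1 at $\rho_j$. Choose $\eta>0$ small in terms of $A$, and then $\sigma_0$ large. Let $J$ be the last index with $\rho_J\le\eta N$.

For $\rho\le\eta N$, the relative distance between $g$ and $g^*$ is $O(\eta+N^{-a/2})$ by (4.3). To compare $D$ with $\Psi$, fix $u$ and iterate (7.4) backwards until $\rho_j$ or the region (7.5) is reached. The discrete Gronwall lemma gives, for $\rho_j\le\rho\le\rho_{j+1}\le\rho_J$,
$$\|D_\rho-\Pi_j(D)\rho_j^{-2}\psi^*_\rho\|\le C\mathsf d_j+C_A\Theta_jM_j,\qquad\Theta_j=\rho_j^\kappa\vartheta(\rho_j).\tag{7.6}$$
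The constant $C$ is independent of $A$. The argument is first applied to the majorants themselves, which shows that $M_{j+1}\le CA^2M_j$. Our choice of $\kappa$ ensures that $\rho_j^2\Theta_j\le N^{1-4b}$.

From $\rho_J$ to $N\log^2N$, the kernel in (7.4) has bounded total mass by (4.2). The same Gronwall argument therefore applies. The last step to $r=0$ uses Proposition 5.3(b). Points $u<-\frac12N\log^2N$ have negligible weighted mass and are handled by part (a). Write $\langle\mu,D\rangle=\int\Phi_0\,d\mu$ for the combination corresponding to $D$. For every $\mu$ of size $N$, we obtain
$$|\langle\mu,D\rangle|\le CN^{-1}\big(\mathsf d_J+\Theta_JM_J\log^2N\big).\tag{7.7}$$

*Step 3: a reference response.* Let $\phi^\circ$ be $e^{-\sigma_0}$ times the response of $\mathcal R$ at the midpoint of its window. We have $\bar h(X,Y)\ge c(Y^q-X^q)$ and $EW_r^q\ge p_\tau^q$. Integrating over $|x|\le\sqrt\tau$ shows that $\phi^\circ_{\rho_0}\ge c$ on $[0,\sigma_0]$. Hence $\Pi_0(\phi^\circ)\asymp M_0^\circ\asymp1$. For large $A$, induction in (7.6) gives
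$$\Pi_j(\phi^\circ)\ge cM_j^\circ,\qquad\Pi_{j+1}(\phi^\circ)\ge\tfrac12A^2\Pi_j(\phi^\circ).\tag{7.8}$$
It also gives $\phi^\circ_{\rho_J}\ge cM_J^\circ$ on $[-\frac34\rho_J,-\frac12\rho_J]$.

We next show that
$$\langle\nu,\phi^\circ\rangle\ge cM_J^\circ/N.\tag{7.9}$$
Since $\|\mathcal H_{s_*}\|=1$, the measure $G_\infty$ gives mass at least $c/N$ to $[-CN,-\rho_J]$. Indeed, for large $C$ and small $\eta$, its remaining parts contribute less than $1/2$ to this norm. For $u,u'$ in that interval, the point $u+u'+\rho$ belongs to $[-\frac34\rho_J,-\frac12\rho_J]$ for a range of $\rho$ of length $\rho_J/4$. Throughout this range, $\rho>|u|\vee|u'|+L$. As $G_\rho\ge G_\infty$ on $(-\rho,\infty)$, positivity and (7.4) yield $\phi^\circ_\infty(u)\ge cM_J^\circ$. This proves (7.9).

*Step 4: removal of the growing mode.* Let $\phi$ be the response of $(X,f)$ at time $t$. Start at the first $j_0$ with $\rho_{j_0}\ge8\sigma_t$. By (5.8),
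$$M_{j_0}\le M_t:=C\tau^{-1}e^{C_A\sigma_t/\sigma}\log^{12}\sigma.$$
For a window, $\int_IM_t\,dt\le C\ell\log^{12}\sigma$. The integral is also finite in the setting of (7.3).

At each $\rho_j$, subtract the multiple of $\phi^\circ$ that makes $\Pi_j$ vanish. By (7.8), its coefficient is $O(\mathsf d_j/M_j^\circ)$. By (7.6), the resulting combinations satisfy
$$\mathsf d_{j+1}\le C\mathsf d_j+C_A\Theta_jM_j,\qquad M_{j+1}\le CA^2M_j.$$
Take $A$ so large that $C\le A^b$. Summing these recursions and using (7.7), we obtain $\phi=c_t\phi^\circ+D$ with
$$|c_t|\le CM_t(\sigma_0/\sigma)^{2-b},\qquad|\langle\mu,D\rangle|\le\frac{CM_t}N\Big(\frac N\sigma\Big)^b\Big(1+\frac{N^{1-3b}}{\sigma^2}\Big).\tag{7.10}$$
If $j_0>J$, the same bounds hold with $c_t=0$ by (5.7), after increasing $C_A$.

Apply this first to $\mathcal R$. For $\sigma_t\le2\sigma_0$, the initial lower bound of Step 3 applies, and the later corrections to $c_t$ have relative size $O(1/A)$. Thus $c_t\ge ce^{\sigma_0}$ at these times. The other times contribute $O(e^{-\sigma_0})$ to the integral, so $\int_Ic_t\,dt\ge c$.

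The identity $\partial_{\dot\nu}\mathcal R=0$ now implies
$$|\langle\dot\nu,\phi^\circ\rangle|\le\frac{C(1+|\lambda|)}N\Big(\frac N{\sigma_0}\Big)^b\Big(1+\frac{N^{1-3b}}{\sigma_0^2}\Big).$$
Since $M_J^\circ\ge c(N/\sigma_0)^{2-b}$, estimates (7.7) and (7.9) show that $|\lambda|\le C$. Inserting the last display into (7.10) and (2.2) proves (7.2) and (7.3). ∎

*Proof of Theorem 3.1.* We first reduce to smooth measures. Remove very small and very large jumps, and multiply the others by independent smooth factors close to $1$. For each $j$, the $L^q$-convergence of the chaos expansion lets us make the resulting change arbitrarily small, uniformly over durations up to $e^{CN_j}$. We may thus assume that $\nu_j$ has a smooth density with compact support.

By (3.1), $G_\infty$ gives mass at least $c/N_j$ to $[-CN_j,CN_j]$, and $|s_*(\nu_j)|\le CN_j$. We rescale so that $s_*(\nu_j)=0$.

For $N=2^iN_0$, let $\nu^{(N)}$ have a smooth bump on $[-N-1,-N]$ as its measure $G_\infty$, normalized so that $s_*=0$. Choose $K$ large enough for all the mixtures below to have size $N$. Put $\mathcal R_0=\mathcal R(\nu^{(N_0)})$.

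*Deformation.* A *leg* is a curve
$$\theta(\iota)\big((1-\iota)\nu^{(N)}+\iota\nu'\big),\qquad0\le\iota\le1,$$
on which $\mathcal R=\mathcal R_0$. The factor $\theta$ is defined locally by the implicit function theorem. Starting from $\nu^{(N_0)}$, we follow successive legs with $\nu'=\nu^{(2N)}$. At any stage we also allow a final leg, in which $N\le N_j<2N$ and $\nu'$ is $\nu_j$ with time rescaled by $e^{hN_j}$. Here $|h|\le h_0$, with $h_0$ so small that the operator $\mathcal H_0$ of $\nu'$ has norm in $[1/2,2]$.

We claim that all legs exist and consist of tuned measures. The starting point is tuned by (6.2). As long as a measure is tuned, $s_*=o(N)$ keeps $\theta$ between fixed positive constants. The quantities in (7.1) vary continuously along a leg, uniformly in $X$ and $f$ by (5.7). It therefore suffices to improve both bounds in (7.1) by a factor $1/2$.

For the first bound, take $\sigma=N^{1-a}$, noise in the middle third, and $f(y)=y^{q_\sigma}$. By (6.2), $Ef(X)-1$ is a fixed multiple of
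$$\frac{1+O(N^{-a})}{(\sigma+s_*)\big(k(\sigma+s_*)/\sigma-2\big)}.$$
By (7.2), its relative change along a leg is $O(N^{-7a/8}\log^{12}N)$. Hence $s_*$ changes by at most $N^{1-7a/4}$. Summing over the legs gives $|s_*|\le CN^{1-7a/4}$, which is the required improvement.

For the second bound, fix $\sigma$ and consider the first leg, of size $N'$, with $\sigma\le N'^{1-a}$. At its starting point, (6.2) gives
$$\frac\sigma\ell\operatorname{Err}(g^*)\le C\big(\sigma^{-1/5}+\sigma^{-\kappa/2}+N'^{-a/2}\big)\log^{12}\sigma.$$
By (7.2), all later changes add at most $C(N'^{-7a/8}+\sigma^{-1})\log^{12}\sigma$. The total is below $\frac12\sigma^{-\kappa/4}$ for large $\sigma_0$. This proves the claim.

*Choice of $T_j$.* At the end of a final leg, $s_*(\theta\nu')=o(N)$. Therefore $\theta<1$ for $h=h_0$ and $\theta>1$ for $h=-h_0$. By monotonicity and continuity, some $h$ satisfies $\mathcal R(\nu')=\mathcal R_0$. For this $h$ we have $\theta=1$, so $\nu'$ itself is tuned. We take $T_j=e^{hN_j}$. By (7.1), $\log T_j=o(N_j)$.

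*Convergence.* Fix $X$ as in Section 2. The bounds (7.3) are summable over the legs. Hence, under the rescaled measures $\nu_j$, the moments $EX^q$ converge for all $q\in[q_{\sigma_0/2},q_{\sigma_0}]$. Their limits are those along the reference curve and do not depend on $(\nu_j)$.

Since $q_\sigma\to\alpha$, condition $(B_c)$ and cutting show that bridges of bounded duration are eventually bounded in every $L^p$ with $p<\alpha$. Moments on an interval of exponents determine a law on $[0,\infty)$. Thus $X$ converges in law. By Laplace transforms, the bridges $Z^I$ with common end times converge jointly.

By $(B_c)$, switching off the noise within $e^{-\sigma}$ of the end times changes a bridge by at most $2n^{-c}$ in $L^1$. This removes the restriction to compact $I$. With Gaussian total variation bounds, it also gives asymptotic $L^1$-equicontinuity in $(s,x;t,y)$. The Chapman–Kolmogorov integrals can therefore be approximated uniformly by Riemann sums. Together with independence, this gives joint convergence for arbitrary time intervals, and assertion (2).

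*Properties and uniqueness of the limit.* The assertions about the mean, the moments and short durations follow from $(B_c)$. Lemma 5.1(4), cutting and Jensen's inequality bound $EZ^{-1}$, which proves positivity.

To see that $\mathbf Z$ is nonconstant, fix a large $\sigma$ and keep only the noise at distances $[e^{-\sigma-2L},e^{-\sigma-L}]$ from the initial time. The resulting bridge differs negligibly from a window of scale $\sigma$. By (7.1), its moment of order $q_{\sigma/2}$ is at least $1+cL/\sigma$. By Jensen's inequality, the same holds for the full bridge, and the bound passes to the limit.

So far, $\mathbf Z$ may depend on $K$. Suppose that two choices give $\mathbf Z$ and $\mathbf Z'$. A fixed sequence of Poisson noises converges to both, with time scales $T_j$ and $T_j'$. If a subsequence of $T_j'/T_j$ tended to $0$ or $\infty$, then $(B_c)$ would make one of the limits constant. The ratio therefore has a finite positive limit point, and $\mathbf Z'$ is a diffusive rescaling of $\mathbf Z$. Absorbing this constant into $T_j'$ completes the proof. ∎
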